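\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eE}{\mathscr{E}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\rR}{\mathcal{R}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bpsi}{\overline{\psi}}
\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
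\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\id}{id}

\title[Lefschetz decompositions of Quot schemes]{Minimal Lefschetz decompositions for Quot schemes of locally free quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We refine the Quot formula of Jiang and Toda to a minimal Lefschetz decomposition with respect to the Pl\"ucker line bundle, over any base and in any characteristic. Its residual category is a completely orthogonal sum of derived categories of the dual Quot schemes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lefschetz form of the Quot formula}
Let $X$ be a scheme, or more generally a derived stack over $\ZZ$. Let $\eE$ be a perfect complex of rank $\delta$ on $X$ which is locally a two term complex of vector bundles $(\eE^{-1}\to\eE^0)$. We consider the derived Quot schemes of rank $d$ locally free quotients
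\[
\bG_d:=\mathbf{Quot}_{X,d}(\eE),\qquad \bH_d:=\mathbf{Quot}_{X,d}(\eE^{\vee}[1]).
\]
On both, $\oO(1)$ is the determinant of the universal quotient. If $\eE$ is a presentation of a sheaf $\mathscr G$, these are the derived schemes $\mathbf{Quot}_{X,d}(\mathscr G)$ and $\mathbf{Quot}_{X,d}(\mathscr H)$ of~\cite{To}. The symbol $D$ stands for $\Perf$ or $D_{\rm qc}$, or for the bounded coherent category $D^b$ when $X$ is a noetherian derived Artin stack.

For $\delta\ge0$, the Quot formula is the semiorthogonal decomposition
\begin{align}\label{quot}
D(\bG_d)=\left\langle \binom{\delta}{i}\text{ copies of }D(\bH_{d-i}):0\le i\le\min\{d,\delta\}\right\rangle .
\end{align}
It was conjectured by Jiang~\cite{J1} and proved by Toda~\cite[Theorem~1.1]{To} for $D^b$ and smooth quasi-projective complex varieties $X$. Jiang~\cite{J3} extended it to all bases over $\mathbb Q$, and Jiang--Zong~\cite{JZ} gave a proof over arbitrary bases.

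The canonical bundle of $\bG_d\to X$ is $\oO(-\delta)$ up to a line bundle from $X$, and the pieces of (\ref{quot}) are counted by the subsets of $\ZZ/\delta$. We show that the pieces can be chosen so that the twist by $\oO(1)$ corresponds to rotation of subsets.

A \emph{Lefschetz decomposition}~\cite{Ku} is a semiorthogonal decomposition $\langle\aA_0,\aA_1(1),\aA_2(2),\ldots\rangle$ with $\aA_0\supset\aA_1\supset\cdots$. On $\bG_d$ it has at most $\delta$ nonzero blocks, by Serre duality. Following~\cite{KS}, we set $\aA=\aA_{\delta-1}$ and define the \emph{residual category} $\rR$ by
\[
D(\bG_d)=\langle\rR,\aA,\aA(1),\ldots,\aA(\delta-1)\rangle .
\]
It has an autoequivalence $\tau$, the twist by $\oO(1)$ followed by the left mutation through $\aA$.

For $W\subset\ZZ/\delta$, let $e(W)$ be the length of its orbit under $W\mapsto W+1$. Let $n_k(i)$ be the number of orbits of $i$-element subsets whose length is greater than $k$. Note that $\sum_{k\ge0}n_k(i)=\binom{\delta}{i}$.

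\begin{thm}\label{main}
Let $\delta>0$ and $d\ge0$.
\begin{enumerate}
\item[(i)] There is an $X$-linear Lefschetz decomposition
\[
D(\bG_d)=\langle\aA_0,\aA_1(1),\ldots,\aA_{\delta-1}(\delta-1)\rangle
\]
whose blocks have semiorthogonal decompositions
\[
\aA_k=\left\langle n_k(i)\text{ copies of }D(\bH_{d-i}):0\le i\le\min\{d,\delta\}\right\rangle .
\]
\item[(ii)] Its residual category is a completely orthogonal sum
\[
\rR=\bigoplus_{W\subset\ZZ/\delta,\ e(W)<\delta}\rR_W,\qquad \rR_W\simeq D(\bH_{d-|W|}).
\]
We have $\tau(\rR_W)=\rR_{W+1}$. Locally on $X$, the autoequivalence $\tau^{e(W)}$ of $D(\bH_{d-|W|})$ is a shift of $\otimes\oO(-e(W))$.
\item[(iii)] For $D=\Perf$ the decomposition is optimal in two senses. It is the only Lefschetz decomposition over $X$ whose first block is contained in $\aA_0$. Moreover, if $\aA'\supset\aA$ is a triangulated subcategory such that $\aA',\aA'(1),\ldots,\aA'(\delta-1)$ are semiorthogonal over $X$, then $\aA'=\aA$.
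\end{enumerate}
\end{thm}

Forgetting the Lefschetz structure in (i) gives back (\ref{quot}). In the omitted case $\delta=0$, the formula (\ref{quot}) has a single piece and there is nothing to arrange. The embeddings are explicit Fourier--Mukai functors, see (\ref{Phi}), and they commute with base change.

\begin{exam}
Write $D_i=D(\bH_{d-i})$. For $\delta=4$, the sixteen pieces of (\ref{quot}) are arranged as
\[
D(\bG_d)=\langle D_0\oplus D_2\oplus D_2\oplus D_4,\ \aA,\aA(1),\aA(2),\aA(3)\rangle,\qquad \aA=\langle D_1,D_2,D_3\rangle .
\]
The categories $D_0,D_2,D_4$ live over nested degeneracy loci of $\eE$, so their orthogonality does not come from disjoint supports.
\end{exam}

\begin{rmk}
For $d=1$, part (i) is the projectivization formula~\cite{Ku,JL}. For larger $d$, the statement is modelled on ordinary Grassmannians, where only $\bH_0=X$ is nonempty. There Fonarev~\cite{Fo} constructed Lefschetz collections indexed by cyclic orbits, and Kuznetsov--Smirnov~\cite{KS} proposed that the residual category is completely orthogonal. The purpose of Theorem~\ref{main} is to establish such a structure when $\eE$ is not locally free, so that all the spaces $\bH_{d-i}$ take part.
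\end{rmk}

The proof has three steps. We first use flag correspondences, as in~\cite{To,J3,JZ}, to attach a version of (\ref{quot}) to each interval of length $\delta$ in $\ZZ$. Its pieces are chosen so that morphisms between pieces attached to \emph{different} intervals can be controlled in any characteristic (Proposition~\ref{prop:core}). Next we show that one piece can be moved to another interval without losing fullness, provided semiorthogonality is kept. Finally, Harder--Narasimhan factorizations of binary words give a sequence of such moves which ends at the Lefschetz decomposition. The formula (\ref{quot}) is not used as an input.

\subsection{Applications}
If $\delta$ is prime, the only subsets with a short orbit are $\emptyset$ and $\ZZ/\delta$. We spell out this case for the varieties $G^r_n(C)$ of linear series on a general complex curve $C$ of genus $g$. There is a complex on $X=\Pic^{g-1+\delta}(C)$ with $\bG_{r+1}=G^r_{g-1+\delta}(C)$ and $\bH_{r+1}=G^r_{g-1-\delta}(C)$, see~\cite[Section~1.2]{To}. We put $G^{-1}_n=\Pic^n$, and $G^r_n=\emptyset$ for $r<-1$.

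\begin{cor}
For a prime $\delta$ and $r\ge0$, we have
\[
D^b(G^r_{g-1+\delta}(C))=\left\langle D^b(G^{r}_{g-1-\delta}(C))\oplus D^b(G^{r-\delta}_{g-1-\delta}(C)),\ \aA,\ldots,\aA(\delta-1)\right\rangle,
\]
where $\aA$ consists of $\frac1\delta\binom\delta i$ copies of $D^b(G^{r-i}_{g-1-\delta}(C))$ for $0<i<\delta$.
\end{cor}

\subsection{Notation and convention}
All functors are derived. We work with stable $\infty$-categories, so natural transformations have cones. In $\langle\mathcal S,\mathcal T\rangle$ we have $\RHom(\mathcal T,\mathcal S)=0$. Semiorthogonality \emph{over} $X$ means the vanishing of $\cHom_X$, the push-forward to $X$ of the internal Hom. The right orthogonal of $\mathcal T$ is $\mathcal T^\perp$, and the right adjoint of $\Phi$ is $\Phi^R$. Generated subcategories are thick. We write $[x,y)$ for an interval of integers, and $\bS_\lambda$ for the Schur functor, with $\bS_{(n)}=\Sym^n$. For $d<0$ we put $\bG_d=\bH_d=\emptyset$.

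We refer to~\cite{J2} for derived Quot and flag schemes. They are proper and quasi-smooth over $X$ and commute with base change. The dualizing complex of $\bG_d\to X$ is a shift of $\oO(-\delta)\otimes(\det\eE)^d$.

We call a functor \emph{geometric} if it is obtained, by compositions and cones of $X$-linear natural transformations, from tensor products with perfect complexes and from $f^*,f_*$ for proper quasi-smooth $X$-morphisms $f$. Geometric functors commute with base change and preserve each of the categories $D$. By Grothendieck duality they have geometric left and right adjoints.

\section{Proof of Theorem~\ref{main}}

\subsection{The universal case}
Let $A=\ZZ^a$ and $B=\ZZ^b$ with $\delta=a-b>0$. Until Subsection~\ref{subsec:global}, $X$ is the affine space $\Hom(B,A)$ over $\ZZ$, and $\eE$ is the tautological complex $(B\otimes\oO\to A\otimes\oO)$. We put $\cC(d)=\Perf(\bG_d)$.

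Let $\Gr(A,d)$ be the Grassmannian of rank $d$ quotients $Q=Q_d$ of $A$, with kernel $R$. Then $\bG_d$ is the total space of $\cHom(B,R)$ over $\Gr(A,d)$. Likewise $\bH_d$ is the total space of $\cHom(B',A)$ over $\Gr(B,b-d)$, where $B'$ is the universal quotient of $B$. When nonempty, both are connected, smooth over $\ZZ$ and projective over $X$, and $\oO(1)$ is ample and globally generated. Up to shifts, Serre duality over $X$ reads
\begin{align}\label{serre}
\RHom(F,G)^\vee\cong
\begin{cases}\RHom(G(\delta),F)&\text{on }\bG_d,\\ \RHom(G,F(\delta))&\text{on }\bH_d.\end{cases}
\end{align}

We use the Pieri and Cauchy filtrations and the Borel--Weil--Kempf theorem over $\ZZ$ (see~\cite{We,Ef}), and the following integral form of Kapranov's theorem.

\begin{thm}[\cite{Ka,BLV1,Ef}]\label{thm:kap}
Let $N=\ZZ^{e+c}$, and let $0\to N'\to N\otimes\oO\to Q\to0$ be the tautological sequence on $\Gr(N,c)$. Let $\mu$ and $\lambda^t$ range over partitions with at most $c$ rows and at most $e$ columns.
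\begin{enumerate}
\item[(i)] $\Perf(\Gr(N,c))$ is generated by the bundles $\bS_\mu Q$. It is also generated by the tensor products of $e$ exterior powers of $Q$.
\item[(ii)] $\RHom(\bS_\mu Q,\bS_\lambda N')$ is $\ZZ[-|\lambda|]$ if $\mu=\lambda^t$, and is zero otherwise.
\end{enumerate}
\end{thm}

\subsection{Flag correspondences}
Let $\bG_{d-1}\xleftarrow{q}\mathbf F_d\xrightarrow{p}\bG_d$ be the scheme of flags $\eE\twoheadrightarrow Q_d\twoheadrightarrow Q_{d-1}$, and put $L=\ker(Q_d\to Q_{d-1})$. The map $p$ is the bundle of lines in $Q_d$. For $j\in\ZZ$ we define $\psi_j\colon\cC(d-1)\to\cC(d)$, and record its right adjoint:
\[
\psi_j(F)=p_*\big(q^*(F(-1))\otimes L^j\big),\qquad \psi_j^R(G)=q_*\big(p^*G\otimes L^{d-1-j}\big)[d-1].
\]
Since $\det Q_d=L\otimes\det Q_{d-1}$, we have
\begin{align}\label{twist}
(\psi_jF)(1)\cong\psi_{j+1}(F(1)).
\end{align}
For a sequence $\mathbf j=(j_1,\ldots,j_r)$, put $\psi_{\mathbf j}=\psi_{j_1}\circ\cdots\circ\psi_{j_r}$. For a finite set $U\subset\ZZ$, we define $\psi_U$ by listing $U$ in increasing order. The Borel--Weil--Kempf theorem gives
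\begin{align}\label{BW}
\bS_\lambda Q_d\cong\psi_{\{\lambda_d,\ \lambda_{d-1}+1,\ \ldots,\ \lambda_1+d-1\}}(\oO_X).
\end{align}

We order finite multisets of integers as follows. We write $M\prec M'$ if $|M|<|M'|$, or if $|M|=|M'|$ and the smallest integer having different multiplicities in them occurs more often in $M$. This total order is preserved by translations and by adding a fixed multiset. For a finite interval $I$, let
\[
\uU^I_{\succeq M}\subset\cC(d)
\]
be generated by the images of the functors $\psi_U$, for all subsets $U\subset I$ with $U\succeq M$. We define $\uU^I_{\succ M}$ similarly. Thus $F\in(\uU^I_{\succ M})^\perp$ if and only if $\psi_U^RF=0$ for all $U\subset I$ with $U\succ M$.

\begin{lem}\label{lem:straight}
Let $\mathbf j,\mathbf j'$ be two orderings of a multiset $M$ in $I$. Then $\psi_{\mathbf j}G$ lies in the subcategory generated by $\psi_{\mathbf j'}G$ and $\uU^I_{\succ M}$. If $M$ has a repeated element, then $\psi_{\mathbf j}G\in\uU^I_{\succ M}$.
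\end{lem}
\begin{proof}
The functor $\psi_j\psi_k$ has a kernel on the scheme of flags $\eE\twoheadrightarrow Q_d\twoheadrightarrow Q_{d-2}$, obtained by pushing forward a line bundle along a $\mathbb P^1$-bundle. This gives $\psi_j\psi_j=0$. For $j<k$, put $n=k-j-1$ and $N=\ker(Q_d\to Q_{d-2})$. Up to the common factor $(\det Q_{d-2})^{-2}$, the kernels of $\psi_j\psi_k$ and $\psi_k\psi_j[1]$ are
\[
\Sym^nN\otimes(\det N)^j,\qquad\Gamma^nN\otimes(\det N)^j,
\]
where $\Gamma^n$ is the divided power. The natural map of $\GL_2$-modules $\Gamma^n\to\Sym^n$ over $\ZZ$ is injective, and is bijective on the two extreme weight spaces.

A homogeneous finitely generated $\GL_2$-module $H$ with highest weight $\lambda$ maps to $H_\lambda\otimes\bS_\lambda$ by Frobenius reciprocity, and the kernel and cokernel have smaller highest weights. By induction, $\Sym^n/\Gamma^n$ lies in the subcategory generated by $\Sym^{n-2i}\otimes\det^i$ for $0<i\le n/2$. Hence the cone of $\psi_k\psi_j[1]\to\psi_j\psi_k$ is generated by the functors $\psi_{j+i}\psi_{k-i}$ with $j<j+i<k-i$.

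We have $\{j+i,k-i\}\succ\{j,k\}$. The lemma now follows by exchanging adjacent entries, using descending induction on $M$ among multisets in $I$ of a given size.
\end{proof}

We will use the following consequences. Let $S,W\subset I$, $s\in I\setminus S$ and $j\in I$. First,
\begin{align}\label{incl}
\psi_s(\uU^I_{\succeq S})\subset\uU^I_{\succeq S\cup\{s\}},\qquad \psi_s(\uU^I_{\succ S})\subset\uU^I_{\succ S\cup\{s\}},\qquad\psi_S\psi_jG\in\uU^I_{\succ S}.
\end{align}
Second, comparing $\psi_W$ with $\psi_U\psi_{W\setminus U}$ gives
\begin{align}\label{lead}
F\in(\uU^I_{\succ W})^\perp,\ \psi_W^RF\ne0\ \Longrightarrow\ \psi^R_{W\setminus U}\psi^R_UF\ne0\quad\text{for all }U\subset W.
\end{align}

The next lemma is a weak form of the Clifford relations of~\cite[Theorem~A]{JZ}. We include a proof. It uses the common blow-up from that paper, but only for ordinary Grassmannians.

\begin{lem}\label{lem:cliff}
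Let $U\subset[s+1,s+\delta)$ and $F\in\cC(d)$.
\begin{enumerate}
\item[(i)] If $\psi_U^RF=0$, then $\psi_U^R\psi_sF=0$.
\item[(ii)] If $\psi_U^R\psi_s^RF=0$, then the unit induces an isomorphism $\psi_U^RF\to\psi_U^R\psi_s^R\psi_sF$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\bpsi_j$ be the analogous functors for the Grassmannians $\Gr(A,n)$. We claim that there are isomorphisms of kernels on $\Gr(A,n)\times\Gr(A,n)$
\begin{align}\label{cliff}
\bpsi_t^R\bpsi_u\cong\bpsi_u\bpsi_t^R[1]\quad(0<t-u<a),\qquad \Cone(\id\to\bpsi_t^R\bpsi_t)\cong\bpsi_t\bpsi_t^R[1],
\end{align}
where the map is the unit. For $n=0$ and $n=a$ this follows from the cohomology of line bundles on $\mathbb P^{a-1}$. So let $0<n<a$, and put $h=t-u$.

Let $Y$ parametrize quotients $A\twoheadrightarrow Q_{n+1}\twoheadrightarrow Q_{n-1}$ together with two intermediate quotients $Q^{(1)},Q^{(2)}$ of rank $n$. Forgetting $Q_{n-1}$, or forgetting $Q_{n+1}$, exhibits $Y$ as the blow-up of a smooth scheme along the locus $Q^{(1)}=Q^{(2)}$. Let $E$ be the common exceptional divisor. Put $L_i=\ker(Q_{n+1}\to Q^{(i)})$ and $M_i=\ker(Q^{(i)}\to Q_{n-1})$. Then $L_1=M_2(-E)$ and $L_2=M_1(-E)$. Therefore the kernels of $\bpsi_u\bpsi_t^R[1]$ and $\bpsi_t^R\bpsi_u$ are the push-forwards from $Y$ of
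\[
P:=M_1^{n-1-t}\otimes M_2^u\otimes(\det Q_{n-1})^{-1}[n]\qquad\text{and}\qquad P((h-n)E).
\]
The divisor $E$ is a $\mathbb P^{n-1}\times\mathbb P^{a-n-1}$-bundle over the diagonal. On its fibers $M_1=\oO(-1,0)$ and $L_1=\oO(0,1)$, and
\[
P(iE)|_E=M_1^{n-h+i}\otimes L_1^{-i}\otimes(\det Q^{(1)})^{-1}[n].
\]
Its push-forward vanishes if $h-n<i<h$ or $0<i<a-n$. For $0<h<a$ this covers every step between $P((h-n)E)$ and $P$, which proves the first isomorphism.

For $h=0$ only the step $i=0$ survives, and we get a triangle $\id\to\bpsi_t^R\bpsi_t\to\bpsi_t\bpsi_t^R[1]$. The kernel of $\bpsi_t$ has endomorphism ring $\ZZ$, so the first map is an integer multiple of the unit. Suppose that a prime $\ell$ divides this integer. Then over $\mathbb F_\ell$ the identity is a summand of $\bpsi_t\bpsi_t^R$, so the nonzero kernel $\bpsi_t$ is a summand of $\bpsi_t\bpsi_t\bpsi_t^R=0$. Hence the integer is $\pm1$, and (\ref{cliff}) holds.

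Now let $\iota\colon\bG_d\hookrightarrow X\times\Gr(A,d)$ be the inclusion. Base change gives $\psi_j\iota^*\cong\iota^*\bpsi_j$, hence $\iota_*\psi_j^R\cong\bpsi_j^R\iota_*$. The scheme $\mathbf F_{d+1}$ is the zero locus of $B\to L$ in the bundle of line quotients $R\twoheadrightarrow L$ over $\bG_d$. The Koszul complex gives a filtration of $\iota_*\psi_sF$ with graded pieces
\[
\wedge^iB\otimes\bpsi_{s-i}\iota_*F[i],\qquad0\le i\le b .
\]
For $t\in U$ we have $0<t-(s-i)<a$. So by (\ref{cliff}), $\iota_*\psi_U^R\psi_sF$ is generated by the objects $\bpsi_{s-i}\iota_*\psi_U^RF$. As $\iota_*$ is conservative, (i) follows.

The map $\bpsi_s\iota_*F\to\iota_*\psi_sF$ from the piece $i=0$ is the base change map. So $\iota_*$ of the unit $F\to\psi_s^R\psi_sF$ is the composite
\[
\iota_*F\to\bpsi_s^R\bpsi_s\iota_*F\to\bpsi_s^R\iota_*\psi_sF .
\]
By (\ref{cliff}), its cone is generated by the objects $\bpsi_{s-i}\iota_*\psi_s^RF$ for $0\le i\le b$. Applying $\bpsi_U^R$ and using (\ref{cliff}) again, we obtain (ii).
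\end{proof}

\subsection{The decomposition attached to an interval}
Put $J=[0,\delta)$, and drop the superscript $J$ from $\uU^J$. For $S\subset J$ we define
\[
\kK_S:=\uU_{\succeq S}\cap\uU_{\succ S}^\perp\subset\cC(d),\qquad\vV(d):=\kK_\emptyset=\bigcap_{j\in J}\ker\psi_j^R .
\]
We write $S_{<x}=S\cap[0,x)$ and $S_{\ge x}=S\cap[x,\delta)$. Part (ii) below is what will allow us to compare different intervals.

\begin{prop}\label{prop:core}
{\rm(i)} There is a semiorthogonal decomposition $\cC(d)=\langle\kK_S:S\subset J\rangle$, ordered by $\prec$. Let $\bL_S$ be the left mutation through $\uU_{\succ S}=\langle\kK_W:W\succ S\rangle$. Then $\bL_S\psi_S\colon\vV(d-|S|)\to\kK_S$ is an equivalence with inverse $\psi_S^R$.

{\rm(ii)} For $0\le x\le\delta$, the category $\kK_S$ is contained in
\begin{align}\label{bounds}
\uU^{[0,x)}_{\succeq S_{<x}}\cap\big(\uU^{[x,\delta)}_{\succ S_{\ge x}}\big)^\perp .
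\end{align}
\end{prop}
\begin{proof}
We use induction on $d$ and, for fixed $d$, descending induction on $S$. For each $S$ we prove (ii), the decomposition $\uU_{\succ S}^\perp=\langle\uU_{\succeq S}^\perp,\kK_S\rangle$, and the stated equivalence. The hypothesis for all $W\succ S$ gives
\[
\cC(d)=\langle\uU^\perp_{\succ S},\ \kK_W\ (W\succ S)\rangle,
\]
so $\bL_S$ is defined. For $S=\emptyset$ there is nothing more to prove. Otherwise let $s=\min S$ and $S'=S\setminus\{s\}$, and fix $v\in\vV(d-|S|)$.

We call a morphism $\psi_Sv\to F$ an \emph{approximation} if:
\begin{enumerate}
\item[(a)] its cone lies in $\uU_{\succ S}$;
\item[(b)] the adjoint morphism $v\to\psi_S^RF$ is an isomorphism;
\item[(c)] $F$ lies in (\ref{bounds}) for every $x>s$.
\end{enumerate}

\emph{An approximation exists.} Put $G=\bL_{S'}\psi_{S'}v\in\kK_{S'}\subset\cC(d-1)$ and $F=\psi_sG$. Then (a) follows from (\ref{incl}). Since $S\succ S'$, we have $\psi_{S'}^R\psi_s^RG=0$. So Lemma~\ref{lem:cliff}~(ii) gives $v\cong\psi_{S'}^RG\cong\psi_S^RF$, which is (b). For $x>s$ we have $S_{<x}=S'_{<x}\cup\{s\}$ and $S_{\ge x}=S'_{\ge x}$. Thus (c) follows from (ii) for $G$, by (\ref{incl}) and Lemma~\ref{lem:cliff}~(i).

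\emph{An approximation can be improved.} Let $F$ be an approximation which is not in $\uU_{\succ S}^\perp$, and take the largest $W\succ S$ with $\psi_W^RF\ne0$. By induction there is a triangle
\[
F_W\to F\to F',\qquad F_W\in\kK_W,\quad F'\in\uU_{\succeq W}^\perp .
\]
We show that $F'$ is again an approximation. Condition (a) is clear.

Let $x>s$. By (\ref{lead}) we have $\psi^R_{W_{\ge x}}F\ne0$, so (c) for $F$ gives
\begin{align}\label{ineq}
W_{\ge x}\preceq S_{\ge x}.
\end{align}
Since $W\succ S$ and the order is compatible with unions, it follows that $W_{<x}\succ S_{<x}$. Hence (ii) for $W$ shows that $F_W$ lies in (\ref{bounds}), and so does $F'$. This is (c).

If $W$ contained $S$, then (\ref{lead}) and (b) would give $\psi^R_{W\setminus S}v\ne0$, contrary to $v\in\vV(d-|S|)$. So $W_{\ge s}\ne S$. On the other hand, (\ref{ineq}) for $x=s+1$ gives $W_{\ge s}\preceq S$. Therefore $S\succ W_{\ge s}$, and (ii) for $W$ with $x=s$ gives $\psi_S^RF_W=0$. This proves (b) for $F'$.

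\emph{Conclusion.} After finitely many improvements we have $F\in\uU_{\succ S}^\perp$, and then $F=\bL_S\psi_Sv$ by (a). It lies in (\ref{bounds}) for $x>s$ by (c). It also does for $x\le s$, because then $S_{<x}=\emptyset$ and $S_{\ge x}=S$.

By (\ref{incl}), $\psi_S^R$ sends $\uU_{\succ S}^\perp$ to $\vV(d-|S|)$. So it is right adjoint to $\bL_S\psi_S\colon\vV(d-|S|)\to\uU_{\succ S}^\perp$, and the unit is invertible by (b). Thus $\bL_S\psi_S$ is fully faithful, with image in $\kK_S$. For $G\in\uU_{\succ S}^\perp$, the cone of the counit at $G$ is killed by $\psi_S^R$, so it lies in $\uU_{\succeq S}^\perp$. If $G\in\kK_S$, this cone also lies in $\uU_{\succeq S}$ and hence vanishes. So the image is all of $\kK_S$, and the induction is complete.
\end{proof}

\subsection{The dual Quot schemes}
Let $\mathscr R$ be the fiber of $\eE\to Q$ on $\bG_{d+\delta}$, and put $\mathbf I=\mathbf{Quot}_{\bG_{d+\delta},d}(\mathscr R^\vee[1])$. The map $\eE^\vee[1]\to\mathscr R^\vee[1]$ is surjective on $\mathcal H^0$, so we obtain
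\[
\bH_d\xleftarrow{r_-}\mathbf I\xrightarrow{r_+}\bG_{d+\delta}.
\]
This is one of the incidence correspondences of~\cite{J3}. Explicitly, $\mathbf I$ is the total space of $\cHom(B',R)$ over a product of two Grassmannians, where $B'$ and $R$ both have rank $b-d$. In particular $r_\pm$ are proper and quasi-smooth. Let $\Xi$ be the left adjoint of $r_{-*}r_+^*$.

The full faithfulness in the next lemma is the known embedding for a Grassmannian flip, and we follow the usual argument (compare~\cite{BLV2,DS,J3}).

\begin{lem}\label{lem:flip}
The functor $\Xi$ is an equivalence from $\Perf(\bH_d)$ to $\kK_J\subset\cC(d+\delta)$.
\end{lem}
\begin{proof}
If $d>b$, both spaces are empty. So let $e=b-d\ge0$. Both $r_\pm$ have the following form $r\colon Z\to Y$. The scheme $Y$ is the total space of $\cHom(M,N)$, with $M$ of rank $e$ and $N$ trivial of rank $e+c$, and $Z\subset Y\times\Gr(N,c)$ is the locus where $M\to N$ factors through $N'$. Namely, $(M,N',c)$ is $(B',R,d+\delta)$ for $r_-$ and $(R^\vee,B'^\vee,d)$ for $r_+$.

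Let $T$ be a tensor product of $d$ exterior power functors. We claim that $T(M)\to r_*T(N')$ is an isomorphism. The terms of the Koszul resolution of $\oO_Z$ are filtered by the bundles $\bS_{\mu^t}M\otimes(\bS_\mu Q)^\vee$, placed in degree $-|\mu|$. By Theorem~\ref{thm:kap}~(ii), if $\lambda_1\le c$ then $r_*\bS_\lambda N'$ is a vector bundle of the same rank as $\bS_\lambda M$. As $d\le c$, the functor $T$ is filtered by such $\bS_\lambda$. So our map is a map of vector bundles of equal rank. It is an isomorphism where $r$ is one, that is, outside a closed subset of codimension at least two. The claim follows.

The tautological map $T(B')\to T(R)$ on $\mathbf I$ has two adjoints, $\Xi T(B')\to T(R)$ and $T(B')\to r_{-*}r_+^*T(R)$. The first is dual to the map in the claim for $r_+$, and the second is the map in the claim for $r_-$. So both are isomorphisms, and the unit of $\Xi$ is invertible at $T(B')$. These objects generate $\Perf(\bH_d)$ by Theorem~\ref{thm:kap}~(i). Hence $\Xi$ is fully faithful, and its image is generated by the bundles $T(R)$.

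By the exact sequences
\[
0\to\wedge^nR\to\wedge^nA\otimes\oO\to\wedge^{n-1}A\otimes Q\to\cdots\to\Sym^nQ\to0,
\]
the image is also generated by the tensor products of $d$ symmetric powers of $Q$. By the Pieri filtration, it is generated by the $\bS_\mu Q$ where $\mu$ has at most $d$ rows.

On the other hand, $\kK_J=\uU_{\succeq J}$ is generated by the objects $\psi_J(\bS_\lambda Q_d)$, for all partitions $\lambda$ with at most $d$ rows. We apply (\ref{BW}). If $\lambda_d<\delta$, this object vanishes, since by Lemma~\ref{lem:straight} any composite of $\delta+1$ functors $\psi_j$ with $j\in J$ is zero. Otherwise it is $\bS_\mu Q$ with $\mu=(\lambda_1-\delta,\ldots,\lambda_d-\delta)$. So the two categories coincide.
\end{proof}

Together with Proposition~\ref{prop:core}, this gives equivalences
\begin{align}\label{Phi}
\Phi_S:=\bL_S\circ\psi_S\circ\psi_J^R\circ\Xi\colon\Perf(\bH_{d-|S|})\xrightarrow{\ \sim\ }\kK_S .
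\end{align}
Here $\bL_S$ is the composite of the functors $\Cone(\Phi_W\Phi_W^R\to\id)$ for $W\succ S$, with the largest $W$ applied first. By descending induction, every $\Phi_S$ is geometric. In particular $\kK_S$ is admissible.

The following lemma uses the method of Kawatani--Okawa~\cite{KO}.

\begin{lem}\label{lem:indec}
The category $\Perf(\bH_d)$ has no nontrivial semiorthogonal decomposition.
\end{lem}
\begin{proof}
Let $\Perf(\bH_d)=\langle\mathcal S,\mathcal T\rangle$. By (\ref{serre}) we have $\RHom(\mathcal S,\mathcal T(\delta))=0$. For a line bundle $M$, take the triangle $G\to M\to F$ with $G\in\mathcal T$ and $F\in\mathcal S$. The map $F\to G[1]$ is killed by every section of $\oO(\delta)$, so it vanishes locally. Thus locally $M\cong F\oplus G$, and the supports of $F$ and $G$ are disjoint and cover $\bH_d$. By connectedness, $M$ lies in $\mathcal S$ or in $\mathcal T$.

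If $M\in\mathcal S$ and $M'\in\mathcal T$, then $\Hom(M',M)=\Hom(M,M'(\delta))=0$. This is impossible for $M'=M(\pm1)$. So all the $\oO(n)$ lie in the same component, and they generate $\Perf(\bH_d)$.
\end{proof}

\subsection{Changing the interval}
From now on we regard $W\subset\ZZ/\delta$ as a $\delta$-periodic subset of $\ZZ$. We write $W[x,y)$ for $W\cap[x,y)$, and also for the corresponding word of length $y-x$ in the letters $0,1$, with $1$ marking the elements. Thus $\prec$ is a total order on the words of each given length. For $m\in\ZZ$ we put
\[
\kK(W,m):=\kK_{(W-m)\cap J}\otimes\oO(m)\ \simeq\ \Perf(\bH_{d-|W|}),
\]
where $|W|$ is the cardinality in $\ZZ/\delta$. By definition $\kK(W,m)(1)=\kK(W+1,m+1)$.

\begin{lem}\label{lem:vanish}
Let $k<l<k+\delta$. Then $\RHom(\kK(T,l),\kK(S,k))=0$ unless
\begin{align}\label{bad}
T[l,k+\delta)\preceq S[l,k+\delta)\quad\text{and}\quad S[k,l)\preceq T[k,l).
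\end{align}
\end{lem}
\begin{proof}
The interval $I=[l,k+\delta)$ is initial in $[l,l+\delta)$ and final in $[k,k+\delta)$. Proposition~\ref{prop:core}~(ii) and (\ref{twist}) give
\[
\kK(T,l)\subset\uU^I_{\succeq T\cap I},\qquad\kK(S,k)\subset(\uU^I_{\succ S\cap I})^\perp .
\]
This proves the vanishing if the first inequality fails. If the second one fails, the same argument for $l<k+\delta<l+\delta$ gives $\RHom(\kK(S,k+\delta),\kK(T,l))=0$, and we apply (\ref{serre}).
\end{proof}

Consider functions $c$ from the set of subsets of $\ZZ/\delta$ to $[0,\delta)$. We call $(T,S)$ a \emph{bad pair} for $c$ if $k=c(S)$ is less than $l=c(T)$ and (\ref{bad}) holds. We call $c$ \emph{good} if it has no bad pair.

Order the pairs $(W,m)$ first by $m$ and then by the word $W[m,m+\delta)$. If $c$ is good, the categories $\kK(W,c(W))$ are semiorthogonal in this order. We call $c$ \emph{full} if it is good and these categories generate $\cC(d)$. The function $c=0$ is full by Proposition~\ref{prop:core}.

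\begin{lem}\label{lem:move}
If $c$ is full, $c'$ is good, and they differ at a single $W$, then $c'$ is full.
\end{lem}
\begin{proof}
Let $\nN$ be the admissible subcategory generated by the components other than the one indexed by $W$. The projection to $\nN^\perp$ embeds both $\kK(W,c(W))$ and $\kK(W,c'(W))$ as admissible subcategories. Indeed, on each of them it is the left mutation through the preceding components. The first image is all of $\nN^\perp$, so $\nN^\perp\simeq\Perf(\bH_{d-|W|})$. If this category is nonzero, so is the second image, and it equals $\nN^\perp$ by Lemma~\ref{lem:indec}.
\end{proof}

\subsection{Stability of binary words}
We now choose the function $c$. The stability below combines the slope, which underlies the upper triangular diagrams of~\cite{Fo}, with the order used for Lyndon words~\cite{Lo}.

For nonempty words $u,v$ of lengths $m,n$, write $u\le v$ if $u^n\preceq v^m$. Write $u\sim v$ if $u\le v\le u$. This total preorder first compares the proportions of the letter $1$. If they agree, it compares $uuu\cdots$ and $vvv\cdots$ lexicographically, with $1$ before $0$. On words of equal length it coincides with $\preceq$. It has the see-saw property
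\begin{align}\label{seesaw}
u<v\ \Rightarrow\ u<uv<v\text{ and }u<vu<v,\qquad u\sim v\ \Rightarrow\ uv=vu\sim u .
\end{align}
This is clear if the proportions differ. Suppose that they agree. Exchanging adjacent factors repeatedly shows that $u^nv^m$ and $v^mu^n$ compare as $uv$ and $vu$ do. So $u$ and $v$ compare as $uv$ and $vu$ do. Applying this rule to the pairs $(u,uv)$, $(uv,v)$, $(u,vu)$ and $(vu,v)$ gives (\ref{seesaw}).

A word $w$ is \emph{semistable} if $u\ge v$ whenever $w=uv$ with $u,v$ nonempty. Equivalently, every nonempty prefix is $\ge w$. Equivalently again, every nonempty suffix is $\le w$. We say that $W$ is \emph{semistable at} $m$ if $W[m,m+\delta)$ is semistable.

\begin{lem}\label{lem:HN}
The integers at which $W$ is semistable form one coset of $e(W)\ZZ$. Let $m_W$ be the least nonnegative one. Then there is a factorization into semistable words
\begin{align}\label{HN}
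W[0,m_W+\delta)=u_1\cdots u_ru_{r+1},\qquad u_1<\cdots<u_{r+1}=W[m_W,m_W+\delta).
\end{align}
\end{lem}
\begin{proof}
If $u\ge v$ are semistable, then $uv$ is semistable. Indeed a prefix of $u$ is $\ge u\ge uv$, and a suffix of $v$ is $\le v\le uv$.

Cut the cyclic word $W$ into letters, and merge adjacent factors $u,v$ whenever $u\ge v$. The factors cannot increase strictly around a circle, so we end with a single factor. Hence $W$ is semistable at some integer. If it is semistable at $k$ and $l$, with $k<l<k+\delta$, then $W[k,l)\sim W[l,k+\delta)$. These words commute by (\ref{seesaw}), so $l-k$ is a period of $W$. This proves the first assertion.

The same merging gives $W[0,m_W)=u_1\cdots u_r$ with semistable $u_1<\cdots<u_r$. Put $w=W[m_W,m_W+\delta)$, and suppose that $r>0$ and $u_r\ge w$. By periodicity $w=w'u_r$, with $w'$ nonempty. Since $w$ is semistable, we get $u_r\sim w\sim w'$, and $w'$ is semistable. Then $u_rw'$ is semistable, contrary to the minimality of $m_W$.
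\end{proof}

\begin{prop}\label{prop:full}
If every $W$ is semistable at $c(W)$, then $c$ is full.
\end{prop}
\begin{proof}
Such a function is good. Indeed a bad pair would give
\[
S[k,l)\le T[k,l)\le T[l,k+\delta)\le S[l,k+\delta)\le S[k,l),
\]
which forces $S=T$. By Lemma~\ref{lem:move}, it therefore suffices to treat $c(W)=m_W$.

We reach this function from $c=0$ by single moves. For each $W$ and each factor $u_i=W[x,y)$ of (\ref{HN}) with $i\le r$, there is one move, which changes $c(W)$ from $x$ to $y$. We perform all the moves in the following order:
\begin{enumerate}
\item a move with smaller $u_i$ comes first;
\item if the factors are equivalent, the move with larger $y$ comes first;
\item if the values of $y$ also agree, the move with larger $W[y,y+\delta)$ comes first.
\end{enumerate}
The moves of a fixed $W$ then occur in their natural order. By Lemma~\ref{lem:move}, it is enough to show that every intermediate function $c$ is good.

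Suppose that $(T,S)$ is a bad pair, with $k=c(S)<l=c(T)$. Let $u$ be the factor of the last move made by $T$. The word $T[k,l)$ is a suffix of a product of semistable words which are $\le u$. The word $T[l,k+\delta)$ is a prefix of a product of semistable words which are $>u$. So (\ref{seesaw}) and (\ref{bad}) give
\begin{align}\label{chain}
S[k,l)\le T[k,l)\le u<T[l,k+\delta)\le S[l,k+\delta).
\end{align}
Thus $S$ is not semistable at $k$, and it still has a move to make. Let $u'=S[k,l')$ be the factor of its next move. Since the later factors of $S$ are $>u'$, we have $u'\le S[k,l)$, strictly if $l>l'$.

The move of $T$ came before that of $S$, so $u\le u'$ by rule (1). Together with (\ref{chain}), this gives $u'\sim S[k,l)\sim T[k,l)\sim u$ and $l\le l'$. Rule (2) then forces $l=l'$. The words $S[k,l)$ and $T[k,l)$ are equivalent and of equal length, hence equal. By (\ref{bad}) and $S\ne T$, we obtain
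\[
T[l,l+\delta)=T[l,k+\delta)\,T[k,l)\ \prec\ S[l,k+\delta)\,S[k,l)=S[l,l+\delta).
\]
This contradicts rule (3).
\end{proof}

\subsection{Lefschetz decomposition and residual category}
For $0\le k<\delta$ we define
\begin{align}\label{Ak}
\aA_k:=\langle\kK(W,0):W\text{ is semistable at }0,\ e(W)>k\rangle .
\end{align}
By Lemma~\ref{lem:HN}, each orbit contains exactly one $W$ which is semistable at $0$. So $\aA_k$ consists of $n_k(i)$ copies of $\Perf(\bH_{d-i})$. Moreover $\aA_k(k)$ is generated by the $\kK(W,m_W)$ with $m_W=k$. Hence Proposition~\ref{prop:full} gives
\begin{align}\label{lef}
\cC(d)=\langle\aA_0,\aA_1(1),\ldots,\aA_{\delta-1}(\delta-1)\rangle .
\end{align}

Let $\pi\colon\cC(d)\to\rR$ be the left adjoint of the inclusion of the residual category. By (\ref{serre}) we have $\cC(d)=\langle\aA,\rR(1),\aA(1),\ldots,\aA(\delta-1)\rangle$. It follows, as in~\cite[Section~2]{KS}, that $\tau$ is an autoequivalence and that
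\begin{align}\label{tau}
\tau^kF=\pi(F(k))\qquad(F\in\rR,\ 0\le k\le\delta).
\end{align}
We call $W$ \emph{short} if $e(W)<\delta$. In that case $e(W)\le\delta/2$.

\begin{prop}\label{prop:res}
For short $W$, the category $\rR_W:=\pi\kK(W,m)$ is the same for all $m\in[0,\delta)$ at which $W$ is semistable, and it is equivalent to $\kK(W,m)$. We have $\rR=\bigoplus_W\rR_W$ and $\tau(\rR_W)=\rR_{W+1}$.
\end{prop}
\begin{proof}
Let $c$ be as in Proposition~\ref{prop:full}. The components which are not short do not depend on $c$, and they generate $\langle\aA,\ldots,\aA(\delta-1)\rangle$. We mutate the short components to the left of them. This shows that $\pi$ is fully faithful on each short component, and that the categories $\pi\kK(W,c(W))$ form a semiorthogonal decomposition of $\rR$, in the order of the pairs $(W,c(W))$.

Fix a short $W$ with $e=e(W)$, which is semistable at $m$ and $m+e$ in $[0,\delta)$. Let $W'\ne W$ be short, with $e'=e(W')$. Its first and last semistable positions in $[0,\delta)$ are $m'=m_{W'}$ and $m'+\delta-e'$. We claim that one of the two corresponding pairs does not lie between $(W,m)$ and $(W,m+e)$. Otherwise $\delta-e'\le e$, so $e=e'=\delta/2$ and $m'=m$. Then the word of $W'$ is larger than that of $W$ at $m$, and smaller at $m+e$. This is impossible, as both have period $e$.

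Choose $c(W')$ outside this range for every short $W'\ne W$. The choices $c(W)=m$ and $c(W)=m+e$ then give two decompositions of $\rR$ with the same components to the left and to the right of the one indexed by $W$. Hence $\pi\kK(W,m)=\pi\kK(W,m+e)$, and $\rR_W$ is well defined.

For any two distinct short $W,W'$, we may choose $c(W)<\delta/2\le c(W')$. So $\RHom(\rR_{W'},\rR_W)=0$, and by symmetry the decomposition is completely orthogonal.

Finally let $W$ be semistable at $0$, and let $F\in\kK(W,0)$. The cone of $F\to\pi F$ lies in $\aA$, so (\ref{tau}) gives
\begin{align}\label{taupi}
\tau^k\pi F=\pi(F(k))\qquad(0\le k<\delta).
\end{align}
Hence $\tau^k(\rR_W)=\rR_{W+k}$ for $0\le k\le e(W)$, which proves the last assertion.
\end{proof}

We determine the return map by the argument of Bondal--Orlov~\cite{BO}.

\begin{lem}\label{lem:return}
Let $W$ be short, $e=e(W)$ and $Z=\bH_{d-|W|}$. The autoequivalence $\rho$ of $\Perf(Z)\simeq\rR_W$ induced by $\tau^e$ is $X$-linearly isomorphic to a shift of $\otimes\oO(-e)$.
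\end{lem}
\begin{proof}
We may assume $Z\ne\emptyset$. The functor $\rho$ is geometric. So it has a kernel $P$ on the derived fiber product $Z\times_XZ$, whose push-forward $P'$ to $Z\times Z$ is bounded and coherent.

Let $z$ be a point of $Z$ with values in an algebraically closed field $K$. Over $K$, the equivalence $\rho$ commutes with the relative Serre functor, hence with $\otimes\oO(\delta)$. So $\rho(\oO_z)$ is supported on a fiber of $Z\to X$ and is invariant under an ample twist. It therefore has finite support. It has no negative self-extensions and its endomorphism ring is $K$, so it is a shift of the structure sheaf of a point~\cite[Lemma~4.5]{Hu}.

Consequently the support of $P'$ is finite over the first factor, and the push-forward of $P'$ to that factor is a shifted line bundle. So $P'$ is a shifted line bundle on the graph of an $X$-morphism $f\colon Z\to Z$. On the dense open subset where $B'\to A$ is injective, a point of $Z$ is determined by its image in $X$. Hence $f=\id$. Push-forward along the closed immersion $Z\times_XZ\to Z\times Z$ is conservative, $t$-exact and fully faithful on hearts. Thus $P$ itself is a shift of a line bundle $M$ on the diagonal.

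By (\ref{tau}) and (\ref{serre}), $\tau^\delta$ is a shift of the inverse Serre functor of $\rR$ over $X$. So $M^{\delta/e}\cong\oO(-\delta)$. The group $\Pic(Z)$ is torsion free, because $Z$ is a vector bundle over a Grassmannian. Therefore $M\cong\oO(-e)$.
\end{proof}

\subsection{General bases and optimality}\label{subsec:global}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ and $\eE$ be arbitrary. The definitions of $\psi_j$ and $\Xi$ use only the complex $\eE$. So (\ref{Phi}) and the recursion following it define geometric functors $\Phi_S$, compatible with base change. We define $\kK(W,m)$ as the image of $\oO(m)\otimes\Phi_{(W-m)\cap J}$, and $\aA_k$ by (\ref{Ak}).

Each assertion in (\ref{Ak}), (\ref{lef}) and Proposition~\ref{prop:res} amounts to the vanishing of geometric functors built from these, as follows.
\begin{itemize}
\item $\Phi$ is fully faithful if and only if $\Cone(\id\to\Phi^R\Phi)=0$.
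\item The images of $\Phi'$ and $\Phi$ are semiorthogonal if and only if $\Phi^R\Phi'=0$.
\item A semiorthogonal collection is full if and only if the composite of the functors $\Cone(\Phi\Phi^R\to\id)$ vanishes.
\item The image of $\Phi'$ lies in that of a fully faithful $\Phi$ if and only if $\Cone(\Phi\Phi^R\to\id)\circ\Phi'=0$.
\end{itemize}
Such a vanishing can be tested on affine derived schemes over $X$ on which $\eE$ is a map of free modules. There $\eE$ is pulled back from the universal case along an affine morphism. The pull-backs of perfect complexes then generate $D_{\rm qc}$ under colimits, and our functors vanish on them. This proves (i) and (ii), the last assertion of (ii) being the base change of Lemma~\ref{lem:return}.

It remains to prove (iii). We first note that, for short $W$ and perfect $G\in\rR_W$,
\begin{align}\label{nonzero}
\cHom_X(\tau^{e(W)}G,G)=0\ \Longrightarrow\ G=0 .
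\end{align}
Indeed we may work locally on $X$ and use (ii). A section of $\oO(e(W))$ on $\bH_{d-|W|}$ which does not vanish at some point of the support of $G$ gives a nonzero morphism $G(-e(W))\to G$.

Let $\aA'\supset\aA$ be as in (iii). Take an object of $\aA'$, and let $G$ be its left mutation through $\aA$. Then $G\in\aA'\cap\rR$. By (\ref{tau}),
\[
\cHom_X(\tau^kG,G)=\cHom_X(G(k),G)=0\qquad(0<k<\delta).
\]
Write $G=\bigoplus G_W$ with $G_W\in\rR_W$. For $k=e(W)$, the left hand side has $\cHom_X(\tau^kG_W,G_W)$ as a summand. So $G=0$ by (\ref{nonzero}), and $\aA'=\aA$.

Finally let $\langle\aA_0',\aA_1'(1),\ldots\rangle$ be a Lefschetz decomposition over $X$ with $\aA'_0\subset\aA_0$. For $F\in\aA'_k$ we have $\cHom_X(F(j),F)=0$ for $1\le j\le k$. If $k\ge\delta$, Serre duality gives $F=0$. Let $k<\delta$, and let $F_W\in\kK(W,0)$ be the components of $F\in\aA_0$, where $W$ is semistable at $0$.

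For two distinct such $W,W'$ and $0<j<\delta$, the sets $W+j$ and $W'$ are distinct. So Proposition~\ref{prop:full}, transported to $X$ as above, gives $\cHom_X(F_W(j),F_{W'})=0$. We deduce that
\begin{align}\label{split}
\cHom_X(F(j),F)\cong\bigoplus_W\cHom_X(F_W(j),F_W).
\end{align}
To see this, let $F''\to F\to F'$ be a step of the filtration of $F$. The vanishing gives a triangle
\[
\cHom_X(F''(j),F'')\to\cHom_X(F(j),F)\to\cHom_X(F'(j),F').
\]
It is split by the restriction to $\cHom_X(F''(j),F)\cong\cHom_X(F''(j),F'')$, and (\ref{split}) follows by induction.

Now let $e=e(W)\le k$. The cone of $F_W\to\pi F_W$ lies in $\aA$, and $\cHom_X(F_W(e),\aA)=0$. So (\ref{taupi}) and (\ref{split}) give
\[
\cHom_X(\tau^e\pi F_W,\pi F_W)\cong\cHom_X(F_W(e),F_W)=0 .
\]
By (\ref{nonzero}) we get $F_W=0$. Thus $\aA'_k\subset\aA_k$ for every $k$. Two semiorthogonal decompositions of the same category with componentwise inclusions coincide, so $\aA'_k=\aA_k$.
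\end{proof}

\end{document}
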